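\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Fq{\mathbb{F}_q}
\newcommand\Ql{\Q_\ell}
\newcommand\Qlbar{\overline{\Q}_\ell}
\newcommand\Qpbar{\overline{\Q}_p}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cW{\mathcal{W}}
\newcommand\cY{\mathcal{Y}}
\newcommand\ad{^{\mathrm{ad}}}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\lVert#1\rVert}
\DeclareMathOperator\End{End}
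\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Pic{Pic}
\renewcommand\theenumi{\roman{enumi}}
\renewcommand\labelenumi{(\theenumi)}

\title{Tilting and algebraic approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Scholze's conjecture on approximating the tilt of a projective
variety by algebraic varieties is true for curves and false in every higher
dimension, whatever the residue characteristic. The basic counterexample is a
surface over $\Q$, and no variety which is a set-theoretic complete
intersection in a smooth projective toric variety maps onto it.
\end{abstract}

\section*{Introduction}

Let $K$ be a perfectoid field of characteristic zero, with tilt $K^\flat$.
There is a continuous map
\[
\pi\colon(\PP^n_{K^\flat})\ad\to(\PP^n_K)\ad,\qquad
(y_0:\dots:y_n)\mapsto(y_0^\sharp:\dots:y_n^\sharp),
\]
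under which the inverse image of an algebraic variety is usually far from
algebraic. Call a closed subscheme $X\subset\PP^n_K$ \emph{approximable} if,
for every open neighbourhood $\tilde X$ of $X\ad$, there is a closed subscheme
$Y\subset\PP^n_{K^\flat}$ with $\dim Y=\dim X$ and
$Y\ad\subset\pi^{-1}(\tilde X)$. Scholze \cite{Sch1} proved that set-theoretic
complete intersections in smooth projective toric varieties have this
property. This allowed him to deduce the weight-monodromy conjecture for them
from Deligne's theorem in characteristic $p$ \cite{Del}. He conjectured
\cite[Conj.~2.15]{Sch2} that every smooth $X$ is approximable, which would
give the weight-monodromy conjecture in general. His method has been adapted
to abelian varieties \cite{Wear} and to $p$-adic cohomology \cite{BKV}, in
both cases for complete intersections. Rapoport \cite[\S2]{Rap} has raised the
possibility that every smooth projective variety is a set-theoretic complete
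intersection in a toric variety.

Here we find the dimensions in which the conjecture holds. Every curve is
approximable (Theorem \ref{thm:curves}). On the other hand, for each $p$ there
is a smooth projective surface over $\Q$ such that no variety mapping onto it
is approximable, in any projective embedding (Theorem \ref{thm:surfaces}). So
the conjecture is true in dimension $d$ exactly when $d\le1$, it cannot be
repaired by passing to alterations, and Rapoport's question has a negative
answer (Corollary \ref{cor:main}). The weight-monodromy conjecture itself is
left open; for surfaces it is a theorem \cite{RZ}.

For curves we need only Scholze's results and Abhyankar's lemma. The
counterexample uses the \v Cerednik--Drinfeld uniformisation, the theorem of
Zarhin and Mori on endomorphisms of abelian varieties, the theorem of Esnault
and Kerz on cohomology jump loci, and Abe's crystalline companions.

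The proofs run as follows. Any curve $X$ is dominated by an \'etale cover of a
complete intersection of Fermat type. We approximate the complete intersection
and tilt the cover. This gives a curve $Z$ in characteristic $p$, on whose
untilt the coordinates of $X$ are defined locally, up to a small error. Using
Frobenius and Serre vanishing we write them, up to a small error, as linear
combinations of elements $\sigma^\sharp$ with $\sigma$ algebraic. A second
application of Scholze's theorem, to a linear subspace, removes the linear
combinations.

The surface is an ample divisor in the universal abelian scheme over a Shimura
curve of discriminant $pr$, where $r$ is a second prime. If it were
approximated by a surface $Y$, then $Y$ would also be fibred over a curve, and
the Jacobians of the fibres would have a factor with quaternionic monodromy.
The quaternion algebra would ramify at exactly one prime different from $p$,
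whereas in characteristic $p$ the number of such primes must be even. The plan
of showing that a fibration persists, and then contradicting the existence of
an isogeny factor, is that of van Dobben de Bruyn \cite{vDdB}, who used it to
obstruct lifting to characteristic zero.

\emph{Notations and terminology:} $p$ is the residue characteristic of $K$,
and $\ell$ denotes a prime different from $p$. We write $C$ for a completed
algebraic closure of $K$, $F=C^\flat$ for its tilt, and $k$ for their common
residue field. Absolute values are normalised so that $|y^\sharp|=|y|$. For
vectors, $\norm{x}=\max|x_i|$, and $\sharp$ is applied to each coordinate. A
\emph{variety} over an algebraically closed field is integral. We write $H^*$
for cohomology with coefficients in $\Ql$ and $V_\ell$ for the rational Tate
module, and we omit Tate twists.

\section{Tubes and tilting}

We begin with some formal properties of approximability. Let
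$X\subset\PP^n_K$ be cut out by homogeneous polynomials $f_j$ with
coefficients in $\cO_K$. For $\eps\in|p|^{\Q}$ with $\eps<1$, the \emph{tube}
$X(\eps)\subset(\PP^n_K)\ad$ is the quasi-compact open set defined by
\[
|f_j(x)|\le\eps\norm{x}^{\deg f_j}\qquad\text{for all $j$.}
\]
The intersection of the tubes is $X\ad$. By compactness of the constructible
topology they therefore form a basis of neighbourhoods of $X\ad$. If
$x\in C^{n+1}$ represents a point of $X(\eps)$ and
$\norm{x'-x}\le\eps\norm{x}$, then so does $x'$.

\begin{lem}\label{lem:descent}
The following are equivalent:
\begin{enumerate}
\item $X$ is approximable;
\item $X_C$ is approximable;
\item for every $\eps$ there is a closed subscheme $Y\subset\PP^n_F$ of
dimension $\dim X$ such that $y^\sharp\in X(\eps)$ for all $y\in Y(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\pi$ is spectral \cite[Thm.~8.5]{Sch1}, so the inverse image of a
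tube is a quasi-compact open set. Such a set contains $Y\ad$ as soon as it
contains $Y(F)$. Hence (ii) and (iii) are equivalent. Since $\pi$ commutes
with base change, (i) implies (ii).

Conversely, suppose $Y\ad\subset\pi^{-1}X_C(\eps)$. Then $\pi^{-1}X_C(\eps)$
contains a tube $Y(\delta)$. The closure of $Y$ in $\PP^n_{\cO_F}$ is an
$\cO_F$-point of a Hilbert scheme. The algebraic closure of $K^\flat$ is dense
in $F$, so this point is congruent, modulo an element of absolute value
$\delta$, to a point which is algebraic over $K^\flat$. The corresponding
subscheme $Y'\subset\PP^n_F$ lies in $Y(\delta)$. Its image in
$\PP^n_{K^\flat}$ has the same dimension as $Y$ and lies in
$\pi^{-1}X(\eps)$.
\end{proof}

From now on we work over $C$. An equivariant projective embedding of a toric
variety is given by monomials, so it commutes with $\pi$. Scholze's theorem
may thus be stated as follows.

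\begin{thm}[{\cite[Cor.~8.8]{Sch1}}]\label{thm:scholze}
Let $X$ be a set-theoretic complete intersection in a smooth projective toric
variety, equivariantly embedded in $\PP^n_C$. Then $X$ is approximable.
\end{thm}

Linear maps do not commute with $\pi$, but this causes no harm.

\begin{lem}\label{lem:linear}
Let $Z\subset\PP^m_F$ be closed and let $\lambda\colon C^{m+1}\to C^{n+1}$ be
linear. Suppose that $\norm{\lambda(z^\sharp)}\ge c\norm z$ for all $z$ in the
affine cone over $Z$, and let $0<\delta<c$. Then there is a closed subscheme
$Y\subset\PP^n_F$ of dimension $\dim Z$ such that every $y$ in the cone over
$Y$ satisfies
\[
\norm{y^\sharp-\lambda(z^\sharp)}\le\delta\norm z
\]
for some $z$ in the cone over $Z$.
\end{lem}

\begin{proof}
The graph of $\lambda$ is a linear subspace of $\PP^{m+n+1}_C$ of dimension
$m$. By Theorem \ref{thm:scholze}, for any $\delta'<1$ there is a closed
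subscheme $W\subset\PP^{m+n+1}_F$ of dimension $m$ whose points $(z:y)$
satisfy
\[
\norm{y^\sharp-\lambda(z^\sharp)}\le\delta'\max(\norm z,\norm y).
\]
This forces $\norm y\le\max(1,\norm\lambda)\norm z$. So for small $\delta'$
the right side is at most $\delta\norm z$. Moreover $z$ does not vanish on
$W$, so the projection $W\to\PP^m_F$ is finite, hence surjective. On the
inverse image $W_Z$ of $Z$ we have $\norm y\ge c\norm z$. Thus the other
projection $W_Z\to\PP^n_F$ is also defined and finite. Let $Y$ be its image.
\end{proof}

\begin{lem}\label{lem:reembed}
Let $X\subset\PP^n_C$ be approximable, and let $P\colon X\to\PP^N_C$ be a
closed immersion given by forms of degree $e$ with no common zero on $X$. Then
$P(X)$ is approximable.
\end{lem}

\begin{proof}
Write $P=\lambda\circ v$, where $v$ is the Veronese map and $\lambda$ is
linear. By the Nullstellensatz there is $c>0$ with
$\norm{P(x)}\ge c\norm x^e$ on all small tubes around $X$, and $P$ maps a
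sufficiently small tube into any prescribed tube around $P(X)$. Let $Y$
approximate $X$ in such a tube. Since $v(y)^\sharp=v(y^\sharp)$, we can apply
Lemma \ref{lem:linear} to $v(Y)$, with $\delta$ small.
\end{proof}

Let $Y\subset\PP^n_F$ be closed, let $\cY$ be its closure in $\PP^n_{\cO_F}$,
and let $Y_k$ be the reduced special fibre of $\cY$. The reduction map
$Y(F)\to Y_k(k)$ is surjective. As $\cY$ is proper over a henselian ring, it
has the same cohomology and the same finite \'etale covers as $Y_k$. So
cohomology classes and lisse sheaves on $Y_k$ can be pulled back to $Y$; we
call this \emph{specialisation}. The same applies over $C$. The next lemma is
the construction in \cite[\S9]{Sch1}, keeping track of the special fibre.

\begin{lem}\label{lem:coh}
Let $\cP\subset\PP^n_{\cO_C}$ be a closed subscheme, and let $X\subset\cP_C$
be approximable. Then there are a variety $Y\subset\PP^n_F$ of dimension
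$\dim X$ with $Y_k\subset\cP_k$, and a homomorphism of graded rings
$\mu\colon H^*(X)\to H^*(Y)$ compatible with the specialisation maps from
$H^*(\cP_k)$.
\end{lem}

\begin{proof}
Include equations for $\cP$ among those for $X$, so that every point of
$X(\eps)$ reduces into $\cP_k$. By \cite[Thm.~3.6]{Hub2}, for small $\eps$ the
restriction from $X(\eps)$ to $X\ad$ is an isomorphism on cohomology with
coefficients in $\Z/\ell$, hence in every $\Z/\ell^i$. Choose a variety $Y$ of
dimension $\dim X$ in $\pi^{-1}X(\eps)$. Since $y$ and $y^\sharp$ have the
same reduction, $Y_k\subset\cP_k$. The map $\pi$ underlies a morphism of
\'etale topoi \cite[Thm.~8.5]{Sch1}. Together with the comparison of algebraic
and analytic cohomology \cite{Hub1}, this defines
\[
\mu\colon H^*(X)\simeq H^*(X(\eps))\to H^*(Y).
\]

An \'etale $\PP^n_k$-scheme lifts uniquely to an \'etale formal scheme over
$\PP^n_{\cO_C}$, and to one over $\PP^n_{\cO_F}$. After adjoining all
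$p$-power roots of the coordinates, these agree over $\cO_C/p=\cO_F/p^\flat$,
so their generic fibres correspond under tilting. Therefore $\pi$ commutes
with the two morphisms to the \'etale topos of $\PP^n_k$. On $X(\eps)$ and
$Y\ad$ these morphisms factor through the closed subtopos given by $\cP_k$,
and the compatibility follows.
\end{proof}

\section{Curves}

Let $Z$ be a smooth connected projective curve over $F$, let
$u\colon Z\to\PP^1$ be finite, and put $L=u^*\cO(1)$. Consider the affinoids
\[
Z_0=\{|u|\le1\},\qquad Z_1=\{|u|\ge1\},\qquad Z_{01}=Z_0\cap Z_1,
\]
and their algebras $A_0$, $A_1$, $A_{01}$, with the supremum norms. By GAGA,
$H^0(Z,L^q)$ and $H^1(Z,L^q)$ are the kernel and cokernel of
\[
d_q\colon A_0\oplus A_1\to A_{01},\qquad (b_0,b_1)\mapsto b_0-u^qb_1.
\]
Let $R_a$ be the completed perfection of $A_a$, and $R_a^\sharp$ its untilt
over $C$. These glue to perfectoid spaces $Z^{\mathrm{perf}}$ and $Z^\sharp$.
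Call a pair $\sigma=(\sigma_0,\sigma_1)\in R_0\times R_1$ an \emph{algebraic
section} if $\sigma^q\in\ker d_q$ for some power $q$ of $p$. Such a pair
satisfies $\sigma_0=u\sigma_1$, and is a section of the pullback of $L$ to a
finite purely inseparable cover of $Z$.

\begin{lem}\label{lem:glue}
Let $r_a\in R_a$ $(a=0,1)$ satisfy $|r_0-ur_1|\le|p|$ on $Z_{01}$. Then there
is an algebraic section $\sigma$ with $|\sigma_a-r_a|\le|p|^{1/2}$.
\end{lem}

\begin{proof}
Choose $q_0$ with $H^1(Z,L^{q_0})=0$. By the open mapping theorem there is a
constant $c$ such that every $f\in A_{01}$ has a preimage under $d_{q_0}$ of
norm at most $c|f|$. The same $c$ works for all $q\ge q_0$, because
$d_{q_0}(b_0,b_1)=d_q(b_0,u^{q_0-q}b_1)$ and $|u^{-1}|\le1$ on $Z_1$.

Changing $r_a$ by an element of norm at most $|p|$, we may assume that
$r_a^q\in A_a$ for all large powers $q$ of $p$. Then
$d_q(r_0^q,r_1^q)=d_q(b_0,b_1)$ with $|b_a|\le c|p|^q$. Put
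$\sigma_a=r_a-b_a^{1/q}$, and take $q$ so large that
$c^{1/q}\le|p|^{-1/2}$.
\end{proof}

\begin{lem}\label{lem:expand}
Let $e\ge0$, and let $s_a\in R_a^\sharp$ $(a=0,1)$ satisfy $|s_a|\le1$ and
$|s_0-u^\sharp s_1|\le|p|^{(e+1)/2}$. Then there are algebraic sections
$\sigma^{(0)},\dots,\sigma^{(e-1)}$ of norm at most $1$ such that
\[
\Bigl|s_a-\sum_{i<e}p^{i/2}(\sigma^{(i)}_a)^\sharp\Bigr|\le|p|^{e/2}
\qquad(a=0,1).
\]
\end{lem}

\begin{proof}
There is nothing to prove if $e=0$. Let $e\ge1$. The map $\sharp$ induces ring
isomorphisms $R_a^\circ/p^\flat\simeq R_a^{\sharp\circ}/p$, compatible with
restriction to $Z_{01}$. Choose $r_a\in R_a^\circ$ with
$r_a^\sharp\equiv s_a\pmod p$. Lemma \ref{lem:glue} applies, and gives an
algebraic section $\sigma^{(0)}$ of norm at most $1$ with
$(\sigma^{(0)}_a)^\sharp\equiv s_a\pmod{p^{1/2}}$. As $\sharp$ is
multiplicative, $(\sigma^{(0)}_0)^\sharp=u^\sharp(\sigma_1^{(0)})^\sharp$
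exactly. So the elements $p^{-1/2}(s_a-(\sigma^{(0)}_a)^\sharp)$ satisfy the
hypothesis for $e-1$, and we conclude by induction.
\end{proof}

\begin{thm}\label{thm:curves}
Every closed subscheme $X\subset\PP^n_K$ of dimension at most $1$ is
approximable.
\end{thm}

\begin{proof}
By Lemma \ref{lem:descent} we may take $K=C$. A point is a complete
intersection, so we may assume that $X$ is an integral curve.

\emph{Step 1: an \'etale cover of a complete intersection.} Choose linear
forms $u_0,u_1$ with no common zero on $X$. They define a finite map from the
normalisation $X^\nu$ to $\PP^1$. Let $N$ be a common multiple of its
ramification indices. Let $l_0=u_0$, $l_1=u_1$, $l_2,\dots,l_m$ be pairwise
non-proportional linear forms in $u_0,u_1$, with coefficients in $\cO_C$,
whose zeros include the branch points. The equations
\[
w_i^N=l_i(w_0^N,w_1^N)\qquad(2\le i\le m)
\]
define a smooth complete intersection curve $\Phi\subset\PP^m_C$. The map
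$(w_0^N:w_1^N)\colon\Phi\to\PP^1$ has ramification index $N$ at every point
above a zero of some $l_i$. By Abhyankar's lemma, the normalisation $X'$ of
$X^\nu\times_{\PP^1}\Phi$ is \'etale over $\Phi$.

On a tube $\Phi(\rho)$ one has $\norm w=\max(|w_0|,|w_1|)$. So $\Phi(\rho)$ is
the union of the two affinoids $\{|w_a|=\norm w\}$, $a=0,1$. We use the
subscript $a$ for their inverse images in any space over $\Phi(\rho)$. On
$X'_a$ consider the vector of functions
\[
s_a=\gamma\cdot(x_0/u_a,\dots,x_n/u_a),
\]
where $x_0,\dots,x_n$ are the coordinates on $\PP^n$ and $\gamma\in C^\times$.
For suitable $\gamma$ and $c>0$ we have $c\le\norm{s_a}\le1$ at every point.
Also $f_j(s_a)=0$ for the equations $f_j$ of $X$, and
$s_0=(w_1/w_0)^Ns_1$ on the overlap.

\emph{Step 2: thickening and tilting.} Given $\eps$, choose $e$ such that
$\delta=|p|^{e/2}$ satisfies $\delta\le\eps c$ and
$\delta\le\eps c^{\deg f_j}$ for all $j$. For small $\rho$, the cover $X'$
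extends to a finite \'etale cover $X'(\rho)$ of $\Phi(\rho)$; this follows
from \cite[Lemma 7.5]{Sch1}, applied to the two affinoids and their
intersection. Extend $s_a$ to the affinoid $X'(\rho)_a$. After decreasing
$\rho$ we have, at every point,
\begin{equation}\label{eq:approx}
c\le\norm{s_a}\le1,\qquad|f_j(s_a)|\le\delta,\qquad
\norm{s_0-(w_1/w_0)^Ns_1}\le|p|^{(e+1)/2}.
\end{equation}

By Theorem \ref{thm:scholze} there is an integral curve in
$\pi^{-1}\Phi(\rho)$. Let $Z'$ be its normalisation. Untilting
$Z'^{\,\mathrm{perf}}\to(\PP^m_F)^{\mathrm{perf}}$ gives a morphism
$Z'^{\,\sharp}\to\Phi(\rho)$, along which we pull back $X'(\rho)$. Finite
\'etale covers are unchanged by tilting and by perfection \cite[\S7]{Sch1},
and those of $Z'^{\,\mathrm{ad}}$ are algebraic. Taking a component, we obtain
a connected finite \'etale cover $Z\to Z'$ and a morphism
$Z^\sharp\to X'(\rho)$. Under this morphism $(w_1/w_0)^N$ pulls back to
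$u^\sharp$, where $u=(w_1/w_0)^N\colon Z\to\PP^1_F$ is finite.

\emph{Step 3: algebraic coordinates.} Pull the $s_a$ back to $Z^\sharp$. By
\eqref{eq:approx}, Lemma \ref{lem:expand} applies to each of their $n+1$
coordinates, and gives algebraic sections $\sigma^{(i,j)}$ for $0\le i<e$ and
$0\le j\le n$. Together with $w_0^N$ and $w_1^N$, these define a finite map
from a purely inseparable cover of $Z$ to a projective space. Let $Z''$ be the
image, and let $\lambda$ be the linear map whose $j$th coordinate is
$\sum_ip^{i/2}T_{ij}$, where $T_{ij}$ is the coordinate belonging to
$\sigma^{(i,j)}$.

A point of $Z_a(F)$ gives a vector $z$ in the cone over $Z''$, normalised so
that $w_a^N=1$; then $\norm z=1$. It also gives a $C$-point of $Z_a^\sharp$,
at which $s_a$ takes a value $s\in C^{n+1}$. By construction
$\norm{\lambda(z^\sharp)-s}\le\delta$, and by \eqref{eq:approx} we have
$\norm s\ge c$ and $s\in X(\eps)$. Lemma \ref{lem:linear} now yields a curve
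$Y\subset\PP^n_F$, each of whose points has a representative $y$ with
$\norm{y^\sharp-s}\le\delta\le\eps\norm s$ for one of these vectors $s$. Hence
$y^\sharp\in X(\eps)$.
\end{proof}

\section{Monodromy and fibrations}

This section takes place entirely in characteristic $p$. We use the theorem of
Zarhin and Mori \cite{Zar}, \cite[Ch.~XII]{MB}: if $A$ is an abelian variety
over a finitely generated field of characteristic $p$, then the Galois
representation $V_\ell A$ is semisimple, with commutant $\End(A)\otimes\Ql$.

An abelian variety $A$ over $F$ has a semiabelian reduction $\bar A$ over $k$,
functorial in $A$, with a natural inclusion $V_\ell\bar A\subset V_\ell A$
\cite{BL}. Suppose $A$ is the Jacobian of a curve $D$ having a semistable
model with special fibre $\bar D$. Then $\bar A=\Pic^0(\bar D)$, and the
inclusion is the specialisation map $H^1(\bar D)\to H^1(D)$. Call a subspace
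of $V_\ell A$ \emph{rational} if it is the image of $V_\ell G$ under a
homomorphism $\psi\colon G\to\bar A$, where $G$ is a torus or an abelian
variety over $k$.

\begin{lem}\label{lem:hull}
Let $A$ be defined over a finitely generated subfield $F_0\subset F$, and let
$\psi\colon G\to\bar A$ be as above. There is an abelian subvariety
$A'\subset A_F$ with the following property for every $\ell\ne p$. The space
$V_\ell A'$ contains $\psi(V_\ell G)$, and is contained in every subspace of
$V_\ell A$ which contains $\psi(V_\ell G)$ and is stable under some open
subgroup of the Galois group of $F_0$.
\end{lem}

\begin{proof}
Let $I=\{a\in\End(A_F):\bar a\circ\psi=0\}$, and let $A'$ be the reduced
identity component of the common kernel of $I$. Then $V_\ell A'$ is the common
kernel of $I$ on $V_\ell A$, so it contains $\psi(V_\ell G)$. The map
\[
\Hom(G,\bar A)\otimes\Ql\to\Hom(V_\ell G,V_\ell\bar A)
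\]
is injective. This is clear if $G$ is a torus; if $G$ is abelian it follows
from the classical statement, by projecting to the abelian quotient of
$\bar A$. So the annihilator of $\psi(V_\ell G)$ in $\End(A_F)\otimes\Ql$ is
$I\otimes\Ql$. By the theorem of Zarhin and Mori, a subspace $W$ stable under
an open subgroup is the kernel of an element of $\End(A_F)\otimes\Ql$. If $W$
contains $\psi(V_\ell G)$, that element lies in $I\otimes\Ql$, and so kills
$V_\ell A'$.
\end{proof}

Let $S$ be a smooth projective variety over $F$, and let $\Lambda$ be the
largest torsion-free abelian pro-$\ell$ quotient of $\pi_1(S)$. A subspace
$W\subset H^1(S)=\Hom(\Lambda,\Ql)$ determines a formal subtorus $T_W$,
consisting of the continuous characters $\Lambda\to\Qlbar^\times$ which are
trivial on the annihilator of $W$.

\begin{thm}[Esnault--Kerz \cite{EK}]\label{thm:EK}
The set $\Sigma$ of continuous characters $\chi$ of $\Lambda$ with
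$H^1(S,\chi)\ne0$ is a finite union of translates of formal subtori by
characters of finite order.
\end{thm}

We deduce a substitute for the fibration theorem of Siu and Beauville
\cite{Siu,Bea}.

\begin{prop}\label{prop:fibration}
Let $S$ be a smooth projective surface over $F$, with a continuous
homomorphism from $\pi_1(S)$ to a free pro-$\ell$ group $\Pi$ of finite rank
at least $2$. Suppose that $H^1(\Pi)\to H^1(S)$ is injective, and that its
image $U$ is a rational subspace of
$H^1(S)=V_\ell\Pic^0(S)_{\mathrm{red}}$. Then there is a morphism
$g\colon S\to T$ onto a smooth projective curve, with connected fibres, such
that $U\subset g^*H^1(T)$.
\end{prop}

\begin{proof}
The image $\Pi'$ of $\pi_1(S)$ is a closed subgroup of $\Pi$, so it is a free
pro-$\ell$ group, and its rank is at least $\dim U\ge2$. Hence
$H^1(\Pi',\chi)\ne0$ for every character $\chi$ of $\Pi'$. Inflation is
injective on $H^1$, so $T_U\subset\Sigma$.

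By Theorem \ref{thm:EK}, the subspaces $W$ with $T_W\subset\Sigma$ have
finitely many maximal members. The Galois group of a finitely generated field
of definition of $S$ permutes these, so each is stable under an open subgroup.
Lemma \ref{lem:hull} therefore gives an abelian subvariety $A'$ of
$\Pic^0(S)_{\mathrm{red}}$ such that $U\subset V_\ell A'$ and
$T_{V_\ell A'}\subset\Sigma$. Let $B$ be the dual of $A'$, of dimension $b$,
and let $a\colon S\to B$ be induced by the Albanese map. Then $a^*$ identifies
$H^1(B)$ with $V_\ell A'$. It is enough to show that $a(S)$ is a curve, for
then $g$ is given by the Stein factorisation.

Suppose instead that $a(S)$ is a surface. Let $S_n\to S$ be the pullback of
multiplication by $\ell^n$ on $B$, with its projection $a_n\colon S_n\to B$.
The components of $S_n$ are permuted transitively by $B[\ell^n]$, and their
number is bounded because $a^*$ is injective on $H^1$. Every character of
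$B[\ell^n]$ pulls back to an element of $\Sigma$, so
\begin{equation}\label{eq:betti}
\dim H^1(S_n)\ge\ell^{2bn}.
\end{equation}
Let $L$ be very ample on $B$, and let $E_n$ be the inverse image under $a_n$
of a general member of $|L|$. It is numerically equivalent to $\ell^{-2n}$
times the pullback of $a^*L$. Hence both $E_n^2$ and $K_{S_n}\cdot E_n$ are
$O(\ell^{(2b-2)n})$. By Bertini's theorem, the support of $E_n$ in each
component of $S_n$ is an irreducible curve, and this curve has positive
self-intersection. By the Hodge index theorem no nonconstant map to an abelian
variety contracts it, so it generates the Albanese variety of that component.
The adjunction formula now gives $\dim H^1(S_n)=O(\ell^{(2b-2)n})$, contrary
to \eqref{eq:betti}.
\end{proof}

The next result supplies the obstruction. Descending the coefficients of a
crystalline companion in order to control its slopes is a device also used by
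Krishnamoorthy \cite{Kr}.

\begin{prop}\label{prop:parity}
Let $\cB$ be a nonzero abelian scheme over a smooth connected projective curve
$T$ over an algebraically closed field of characteristic $p$. Suppose that,
for every $\ell\ne p$, the image of $\pi_1(T)$ in $\End(V_\ell\cB)$ spans a
quaternion algebra $H_\ell$ over $\Ql$, and is a Zariski dense subgroup of the
group of elements of norm one. Then the number of $\ell\ne p$ for which
$H_\ell$ is a division algebra is finite and even.
\end{prop}

\begin{proof}
Spread out and specialise. For smooth proper curves the specialisation map on
geometric fundamental groups is surjective, so the hypotheses are preserved,
with the same $H_\ell$. We may thus assume that $T$ and $\cB$ are defined over
a finite field $\Fq$. Since $H_\ell$ is simple, we may also replace $\cB$ by a
simple isogeny factor. Let $E$ be the centre of $\End(\cB)\otimes\Q$, and fix
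$\ell$. By the theorem of Zarhin and Mori,
\[
V_\ell\cB\otimes\Qlbar=\bigoplus_{\tau\colon E\to\Qlbar}V_\tau^{\oplus e}
\]
with $V_\tau$ irreducible for the arithmetic fundamental group.

Let $V_0$ be the two-dimensional representation of $H_\ell\otimes\Qlbar$.
Geometrically $V_\tau=V_0\otimes M_\tau$, with trivial action on $M_\tau$. A
lift of Frobenius normalises $\End(V_0)$, so it acts as a tensor product of
two operators, and the second has an eigenline. Hence $\dim M_\tau=1$. Thus
the $V_\tau$ have rank two and differ by geometrically trivial characters.
They have a common adjoint $\cW$, which is irreducible of rank three, with
trivial determinant.

For a closed point $x\in T$, with $q_x$ elements in its residue field, the
characteristic polynomial of Frobenius on $V_\tau$ is $\tau(P_x)$ for a
polynomial $P_x$ over $E$. The eigenvalues on $\cW$ are $1$ and the ratios
$\rho_x^{\pm1}$ of the roots of $\tau(P_x)$. These do not depend on $\tau$, so
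$\rho_x+\rho_x^{-1}\in\Q$. The roots are Weil $q_x$-numbers, so in fact
$\rho_x+\rho_x^{-1}\in\Z[1/p]\cap[-2,2]$. By Chebotarev's theorem and Zariski
density it takes infinitely many values. Fix $x$ for which it is not an
integer. At every place above $p$, the slopes of $\cW$ at $x$ are then
$-s,0,s$ for one and the same $s>0$, where $q_x$ has slope $1$.

We claim that $s\in\Z$. By \cite{Laf,Abe} there is an irreducible
overconvergent $F$-isocrystal $\cN$ on $T$, with coefficients in $\Qpbar$,
which has the same Frobenius polynomials as $\cW$, and it is unique up to
isomorphism. The polynomials are rational, so $\cN$ is isomorphic to its
conjugates over $\Q_p$. Choose a simple $F$-isocrystal $\cN_0$ with
coefficients in $\Q_p$, for the absolute Frobenius, such that $\cN$ occurs in
$\cN_0\otimes\Qpbar$. Then $\cN_0\otimes\Qpbar\simeq\cN^{\oplus j}$ for some
$j$, and $\End(\cN_0)$ is a division algebra of dimension $j^2$ over $\Q_p$.
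At a geometric point above $x$, each of the slopes $-s,0,s$ of $\cN_0$ has
multiplicity $j$. The Frobenius invariants there form a module over
$\End(\cN_0)$ of dimension $j$ over $\Q_p$. So $j=1$, and $s\in\Z$ by the
Dieudonn\'e--Manin classification.

The slopes of $V_\tau$ at $x$ lie in $[0,1]$ and differ by $s$. So they are
$0$ and $1$ at every place above $p$, and $\cB_x$ is ordinary. Furthermore the
determinant of Frobenius at $x$ on $V_\tau$, divided by $q_x$, has absolute
value $1$ at every place, hence is a root of unity. The characters by which
the $V_\tau$ differ therefore have finite order. Enlarge $\Fq$ so that they
become trivial. Then $\Delta=\End(\cB)\otimes\Q$ is a central simple algebra
over $\Q$ of degree $m=\dim\cB$.

We compute its local invariants. For any $\ell'\ne p$, the commutant of
$\Delta$ in $\End(V_{\ell'}\cB)$ has dimension four and contains $H_{\ell'}$,
so it equals $H_{\ell'}$. Thus $\Delta$ and $H_{\ell'}$ have the same
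invariant at $\ell'$. At $p$, the algebra $\Delta\otimes\Q_p$ acts on the
\'etale Tate module of $\cB_x$, of rank $m$, so it is split. Finally, write
$V_\ell\cB\otimes\Qlbar=V_0\otimes M$. The Weil pairing of a polarisation is
invariant under $SL(V_0)$, so it is the product of the alternating form on
$V_0$ and a symmetric form on $M$. The Rosati involution on $\Delta$ is
therefore of orthogonal type. It is also positive, and a positive involution
on a matrix algebra over Hamilton's quaternions is of symplectic type. So
$\Delta$ is split at infinity. The invariants sum to zero, and the result
follows.
\end{proof}

\section{Surfaces}

Choose a prime $r\ne p$. Let $M$ be the Shimura curve over $\Q$ attached to
the indefinite quaternion algebra of discriminant $pr$, with $\Gamma_1(N)$
level structure for some $N\ge5$ prime to $pr$. It is projective and
geometrically connected, of genus at least $2$, and carries a universal
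abelian surface $A\to M$. Let $H$ be the definite quaternion algebra over $\Q$
of discriminant $r$, and $H^1$ its group of elements of norm one. We need the
following consequences of the theorem of \v Cerednik and Drinfeld \cite{Dr},
\cite[III]{BC}.
\begin{itemize}
\item $A\to M$ extends to a projective abelian scheme $\cA\to\cM$, where $\cM$
is a projective semistable curve over $\Z_p$.
\item The components of $\cM_k$ are smooth rational curves. So $\pi_1(\cM_k)$
is the profinite completion of the fundamental group $\Gamma$ of the dual
graph, which is free of rank at least $2$.
\item There is an embedding $\Gamma\subset H^1$ such that, for every
$\ell\ne p$, the lisse sheaf $\cH_\ell$ on $\cM_k$ with stalks $H^1(\cA_c)$ is
given by the action of $\Gamma$ on a free $H\otimes\Ql$-module of rank one.
\end{itemize}
Let $X_0\subset A$ be a smooth ample divisor defined over $\Q$. It is a
geometrically connected surface which maps onto $M$.

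\begin{thm}\label{thm:surfaces}
Let $X\subset\PP^n_C$ be a variety admitting a morphism $\alpha\colon X\to A_C$
whose image has dimension at least $2$ and maps onto $M_C$. Then $X$ is not
approximable. In particular, no variety mapping onto $X_{0,C}$ is
approximable.
\end{thm}

\begin{proof}
Suppose that $X$ is approximable, and let $d=\dim X$.

\emph{Step 1: a surface in characteristic $p$.} Embed $\cA$ in a projective
space over $\cO_C$ by a line bundle $\Theta$. For large $e$, the bundle
$\cO_X(e)\otimes\alpha^*\Theta^{-1}$ embeds $X$ in some $\PP^a_C$, and all
sections of $\cO_X(e)$ are given by forms. By Lemma \ref{lem:reembed} we may
therefore assume that $X\subset\cP_C$, where $\cP=\PP^a\times\cA$ is embedded
over $\cO_C$ by the Segre map, and that $\alpha$ is the second projection. Let
$Y$ and $\mu$ be given by Lemma \ref{lem:coh}, for some fixed $\ell$.

Let $h$, $\theta$ and $\eta$ be the first Chern classes on $\cP$ of $\cO(1)$,
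of $\Theta$, and of an ample line bundle on $\cM$. We use the same letters for
their specialisations. By the hypothesis on $\alpha$, the class
$\theta\eta h^{d-2}$ is a nonzero multiple of $h^d$ in the one-dimensional
space $H^{2d}(X)$. Applying $\mu$, we see that it is nonzero on $Y$. Cut $Y$
by $d-2$ general hyperplanes, choose a suitable component, and resolve its
singularities. This gives a smooth projective surface $S$ with a morphism to
$Y$, such that $\theta\eta\ne0$ in $H^4(S)$. Since $\theta\eta$ comes from
$H^4(\cA_k)$, and $\eta$ from $H^2(\cM_k)$, it follows that
\begin{equation}\label{eq:big}
\begin{gathered}
\text{the image of the reduction map $S(F)\to\cA_k(k)$ lies in no curve,}\\
\text{and the reduction map $S(F)\to\cM_k(k)$ is not constant.}
\end{gathered}
\end{equation}

\emph{Step 2: curves on $S$.} Let $D$ be a smooth connected projective curve
with a morphism to $S$. It has a semistable model mapping to the closure of
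$Y$ \cite{BL,Tem}. The special fibre $\bar D$ maps to $\cA_k$, and hence to
$\cM_k$; call the second map $\phi$. The degrees of $\theta$ and $\eta$ on $D$
can be computed on $\bar D$. So they are non-negative, and they vanish exactly
when the corresponding map is constant. We claim that
\begin{equation}\label{eq:dichotomy}
\text{either $\phi$ is constant, or $H^1(\cM_k)\to H^1(D)$ is injective.}
\end{equation}
Indeed, a nonzero class $x\in H^1(\cM_k)$ remains nonzero in $H^1(M_C)$, so
$x\cup y=\eta$ for some $y\in H^1(M_C)$. Pull this relation back to $X$, apply
$\mu$, and restrict to $D$. If $\phi$ is not constant then $\eta\ne0$ on $D$,
and so $x\ne0$ on $D$.

Any two points of $S$ lie on a curve, so by \eqref{eq:big} there is a $D$ for
which $\phi$ is not constant. In particular $H^1(\cM_k)\to H^1(S)$ is
injective; let $U$ be its image. For this $D$, the pullback to $\bar D$ of the
universal $\Gamma$-cover of $\cM_k$ is trivial on the normalisation of each
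component. So it is given by a homomorphism from the fundamental group of the
dual graph of $\bar D$ to $\Gamma$. The closure of the image $\Gamma_D$ is the
image of $\pi_1(D)$ in $\pi_1(\cM_k)$. By \eqref{eq:dichotomy}, $\Gamma_D$ is
free of rank at least $2$. Proper algebraic subgroups of $SL_2$ are virtually
solvable, so $\Gamma_D$ is Zariski dense in $H^1$. Thus, for \emph{every}
$\ell'\ne p$, the monodromy of $\cH_{\ell'}$ on $S$ is Zariski dense in
$(H\otimes\Q_{\ell'})^1$.

\emph{Step 3: a fibration.} Now take $D\subset S$ smooth and ample. The
restriction $\Pic^0(S)_{\mathrm{red}}\to\Pic^0(D)$ has a left inverse up to
isogeny. Compose the reduction of this left inverse with
$\phi^*\colon\Pic^0(\cM_k)\to\Pic^0(\bar D)$. As $\Pic^0(\cM_k)$ is a torus,
this shows that $U$ is rational. Apply Proposition \ref{prop:fibration}, with
$\Pi$ the pro-$\ell$ completion of $\Gamma$. We get a fibration
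$g\colon S\to T$ with $U\subset g^*H^1(T)$.

By \eqref{eq:dichotomy}, every component of every fibre of $g$ reduces to a
single point of $\cM_k$. The degree of $\theta$ is the same on all fibres. If
it were zero, the reduction map to $\cA_k$ would be constant on each fibre.
Its image would then be that of a single curve dominating $T$, contrary to
\eqref{eq:big}. So this degree is positive.

Normalising the geometric generic fibre and spreading out, we find a smooth
connected curve $T'$ dominating $T$, a smooth projective family of connected
curves $\cD\to T'$ with a section, and a dominant map $\cD\to S$ over $T$
which sends each fibre onto a fibre of $g$. The family is defined over a
finitely generated field $F_0\subset F$. Since $F$ is uncountable, we can
choose $t\in T'(F)$ generic over $F_0$. Let $D$ be the fibre at $t$, and $J$
its Jacobian, defined over $F_0(t)$. By the previous paragraph $\bar D$ maps
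nontrivially to one fibre $\cA_c$, $c\in\cM(k)$. This gives a nonzero
homomorphism
\[
\psi\colon\Pic^0(\cA_c)\to\Pic^0(\bar D)=\bar J.
\]
Let $J'\subset J_F$ be the nonzero abelian subvariety attached to $\psi$ by
Lemma \ref{lem:hull}.

\emph{Step 4: the monodromy of $J'$.} Let $\ell\ne p$ now be arbitrary. The
pullback of $\cH_\ell$ to $\cD$ is trivial on $D$, so it comes from a lisse
sheaf on $T'$. This sheaf is the pullback of $\cH_\ell$ along the map
$T'\to S$ given by the section, so it is unramified on the smooth
compactification of $T'$. Its monodromy is Zariski dense in $(H\otimes\Ql)^1$,
since $\pi_1(\cD)\to\pi_1(S)$ has open image.

The multiplications by powers of $\ell$ on $\cA_k$ define a class in
$H^1(\cA_k,\cH_\ell^\vee)$, whose restriction to each fibre is the identity of
its $H^1$. Specialise this class to $\cD$ and restrict it to $D$. The result
is a $\pi_1(T',t)$-invariant element of $\Hom(H^1(\cA_c),H^1(D))$, and it is
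the map induced by $\psi$. So the image of $\psi$ in $V_\ell J$ is a quotient
of the representation $\cH_\ell$ of $\pi_1(T',t)$. Let $W\subset V_\ell J$ be
the sum of all subrepresentations of $\pi_1(T',t)$ isomorphic to the simple
$H\otimes\Ql$-module. Then $W$ contains the image of $\psi$.

The field $F_0(t)$ is the function field of $T'$ over $F_0$. So the image of
$\pi_1(T',t)$ is a normal subgroup of the image of the Galois group of
$F_0(t)$. That Galois group permutes the finitely many isotypic components of
the normal subgroup, and so an open subgroup of it stabilises $W$. By Lemma
\ref{lem:hull}, $V_\ell J'\subset W$.

Now $J'$ is defined over a finite extension of $\overline{F_0}(t)$, which is
the function field of a smooth projective curve $T''$ over $\overline{F_0}$.
As $W$ is everywhere unramified, $J'$ extends to an abelian scheme over $T''$,
by the criterion of N\'eron--Ogg--Shafarevich. Zariski density survives
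passage to an open subgroup. So for every $\ell\ne p$ the space $V_\ell J'$ is
a nonzero $H\otimes\Ql$-submodule of $W$, on which $\pi_1(T'')$ acts through a
Zariski dense subgroup of $(H\otimes\Ql)^1$. Proposition \ref{prop:parity}
then says that $H$ ramifies at an even number of finite primes different from
$p$. But $r$ is the only one.
\end{proof}

\begin{cor}\label{cor:main}
Let $K$ be any perfectoid field of characteristic zero.
\begin{enumerate}
\item All smooth closed subschemes of dimension $d$ in projective spaces over
$K$ are approximable if and only if $d\le1$.
\item No variety which is a set-theoretic complete intersection in a smooth
projective toric variety over $C$ admits a surjective morphism to $X_{0,C}$.
In particular $X_{0,C}$ is not itself such a complete intersection.
\end{enumerate}
\end{cor}

\begin{proof}
For $d\le1$, (i) is Theorem \ref{thm:curves}. For $d\ge2$, apply Theorem
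\ref{thm:surfaces} and Lemma \ref{lem:descent} to $X_0\times\PP^{d-2}$. Part
(ii) follows from Theorems \ref{thm:scholze} and \ref{thm:surfaces}.
\end{proof}

\end{document}
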